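\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\def\bC{{\mathbb C}}
\def\bQ{{\mathbb Q}}
\def\bP{{\bf P}}
\def\cH{{\mathcal H}}
\def\cT{{\mathcal T}}
\def\tP{\widetilde\Pi}
\def\db{\overline\partial}
\newcommand{\sect}[1]{\vskip6mm\begin{center}{\bf #1}\end{center}\vskip2mm}
\newcommand{\no}[1]{\vskip2mm\noindent{\bf #1}}
\newcommand{\pf}{\vskip1mm\noindent{\it Proof. }}
\begin{document}
\title[Ball quotients with $|\chi|=n+1$]{Ball quotients with the Euler-Poincar\'e characteristic of a projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sect{1. Introduction}

\no{1.1.} Let $B$ be the open unit ball in $\bC^n$, $n\geqslant 2$. By a {\it ball quotient} we mean a manifold $X=B/\Pi$, where $\Pi$ is a torsion-free cocompact lattice of ${\rm PU}(n,1)$. Its Euler-Poincar\'e characteristic is
$$\chi(X)=(-1)^n(n+1)\nu,$$
where $\nu=|\chi(X,{\mathcal O}_X)|$ is a positive integer proportional to the volume. The fake projective planes have $n=2$ and $\nu=1$. Klingler [Kl] and Yeung [Y1] showed that their fundamental groups are arithmetic. Prasad and Yeung [PY1] then examined all arithmetic $\Pi$ with $n=2$ and $\nu=1$, and proved that the fake projective planes fall into twenty-eight classes. Cartwright and Steger [CS] counted one hundred planes in these classes, and found a further surface with $\nu=1$.

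In higher dimension, Prasad and Yeung [PY2] treated the case $\nu=1$ for even $n$, {\it assuming} that $\Pi$ is arithmetic. They found examples for $n=4$ only. For surfaces, arithmeticity under the sole hypothesis $\chi(X)=3$ is a theorem of Yeung [Y2]. In this paper we show that arithmeticity is automatic in every dimension, with no condition on the Betti numbers or the Picard number.

\no{1.2. Theorem.} {\it Let $X=B/\Pi$ be a ball quotient of dimension $n\geqslant2$ with $|\chi(X)|=n+1$. Then $\Pi$ is arithmetic and $n\leqslant 4$. If $n=4$, then $\Pi$ arises from a division algebra of degree $5$ with center $\bQ(\sqrt{-7})$, ramified exactly at the two places over $2$.

In particular, a ball quotient with $\chi(X)=\chi(\bP^n_\bC)$ exists if and only if $n=2$ or $4$, and the lists of {\rm [PY1]} and {\rm [PY2]} account for all of them.}

\vskip2mm
The arithmeticity comes from the next inequality, which excludes $\nu=1$ from dimension two onwards.

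\no{1.3. Theorem.} {\it If $\Pi$ is not arithmetic, then}
$$\Big\lfloor\frac{n+1}2\Big\rfloor\cdot|\chi(X)|\geqslant 2^n+n.$$

We obtain two consequences, both sharp.

\no{1.4. Corollary.} {\it Let $n\geqslant2$. The Chern numbers $c_1^n$ and $c_1^{n-2}c_2$ characterize $\bP^n_\bC$ among compact connected K\"ahler-Einstein manifolds of dimension $n$ if and only if $n\ne2,4$.}

\no{1.5. Corollary.} {\it Every ball quotient satisfies $|\chi(X)|\geqslant 5^{n/4}$. Equality holds exactly for the fourfolds of Theorem 1.2.}

\no{1.6.} Here is an outline of the argument. If $\Pi$ is not arithmetic, one of its Galois conjugates carries a nontrivial variation of Hodge structure other than the uniformizing one. This starting point is that of [Kl] and [Y1], and in all dimensions it is provided by [BFMS] and [BU]. In \S3 we extract from it a Hodge bundle $A$ of rank $p\leqslant(n+1)/2$. Let $L$ be the $(n+1)$-th root of the canonical bundle of $B$. In \S\S4--5 we prove that for $0\leqslant m\leqslant n$ the bundle $A\otimes L^m$ has nonzero $L^2$-harmonic forms in degree $n-m$ and in no other degree. The Hilbert polynomial of $A$ therefore alternates in sign at $0,1,\dots,n$. Its $n$-th difference is $p\nu$, and Theorem 1.3 follows. Arithmetic groups, for $n$ of either parity, are dealt with in \S6 by the method of [PY1] and [PY2].

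Obtaining a sign from the $L^2$-index theorem is an idea of Gromov [G]. The estimate in 5.1 is of Donnelly-Fefferman type [DF]. Lemma 3.2 is a statement of Ax-Schanuel type, close to results of [BU] and [BCFN]; we prove it directly.

We do not decide here whether $\nu=1$ occurs for $n=3$, and we do not treat fake projective spaces without a K\"ahler-Einstein metric. We do not claim that Theorem 1.3 has the right order of magnitude for large $n$.

\sect{2. Preliminaries}

\no{2.1.} Put $N=n+1$, $\delta(z)=1-|z|^2$ and $\psi=-\log\delta$. We give $B$ the complete invariant metric $\omega=i\partial\db\psi$, for which $|\db\psi|^2=|z|^2$. Its volume form is $dV=\delta^{-N}d\lambda$, where $d\lambda$ is a Lebesgue measure. We write $d_B$ for the Kobayashi distance, so that $\delta(z)=\cosh^{-2}d_B(0,z)$. A ball of radius $r$ has volume proportional to $\sinh^{2n}r$.

Let $L\subset B\times\bC^N$ be the line bundle spanned by $(1,z)$, this section having squared norm $\delta$. It is ${\rm SU}(n,1)$-equivariant, its curvature is $\omega$, and $L^N$ is the canonical bundle.

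Let $\tP$ be the inverse image of $\Pi$ in ${\rm SU}(n,1)$. It contains the center $\mu_N$. We fix a torsion-free normal subgroup $\Pi'\subset\tP$ of finite index and put $X'=B/\Pi'$.

\no{2.2.} A {\it bundle of weight $w$} is a $\tP$-equivariant hermitian holomorphic vector bundle $F$ on $B$ on which $\zeta\in\mu_N$ acts by $\zeta^w$. For example, $L$ has weight $1$. The Chern forms of $F$ descend to $X$, and we set
$$\chi(F)=\int_X{\rm ch}(F)\,{\rm td}(X).$$
If $N$ divides $w$, then $F$ itself descends, and $\chi(F)$ is an integer by Riemann-Roch. The Euler sequence gives $c(X)=(1-c_1(L))^N$, so $\int_Xc_1(L)^n=\nu$.

\no{2.3. Lemma.} {\it $N\chi(F)$ is an integer for every bundle $F$ of weight $w$.}

\pf Choose $j\geqslant1$ with $j+w\equiv0$ mod $N$. The function ${\rm tr}(g^j)$ on ${\rm GL}_N$ is an integral combination $\sum a_i\,{\rm tr}(g|W_i)$, where the $W_i$ are constituents of $(\bC^N)^{\otimes j}$. Thus $\sum a_i\dim W_i=N$. Each $F\otimes W_i$ descends to $X$. As $W_i$ is flat, the holomorphic Euler characteristic of $F\otimes W_i$ is $\dim W_i\cdot\chi(F)$. \qed

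\no{2.4.} Let $\cH^j(F)$ be the space of $L^2$-harmonic $F$-valued $(0,j)$-forms on $B$. Since $B$ is complete, we have the following facts ([Dem], Chapter VIII).

(a) A $\db$-closed $L^2$-form is the sum of a harmonic form and an $L^2$-limit of forms $\db\beta$, with $\beta$ compactly supported.

(b) $\cH^j(F)$ is dual to $\cH^{n-j}(F^*\otimes L^N)$.

(c) Suppose that the curvature of a hermitian bundle is at least $c\,\omega$ in the sense of Nakano, with $c\geqslant0$. Then $\|\db\alpha\|^2+\|\db^*\alpha\|^2\geqslant cj\|\alpha\|^2$ for every smooth $L^2$-form $\alpha$ of type $(n,j)$ with values in it.

By Atiyah's theorem [A], applied to $B\to X'$, the number $\deg(X'/X)\,\chi(F)$ is the alternating sum of the von Neumann dimensions of the $\cH^j(F)$. A nonzero space has positive von Neumann dimension. Hence:

(d) If $\cH^j(F)\ne0$ for exactly one $j$, then $(-1)^j\chi(F)>0$.

\sect{3. The Hodge bundle of a Galois conjugate}

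\noindent{\it In \S\S3--5 we assume that $\Pi$ is not arithmetic.}

\no{3.1.} A lattice of ${\rm SU}(n,1)$ is arithmetic as soon as it is bounded at every archimedean place of its adjoint trace field other than the given one ([BFMS], Theorem 1.5, or [BU], Theorem 1.3.1 with the Mostow-Vinberg criterion). This rests on the integrality theorem of Esnault and Groechenig [EG]. So there is an automorphism $\sigma$ of $\bC$ such that the representation
$$\rho:\tP\to{\rm SL}_N(\bC),\qquad\rho(\gamma)=\gamma^\sigma,$$
is unbounded and satisfies
\begin{equation}
{\rm tr\,Ad}\,\rho(\gamma)\ne{\rm tr\,Ad}\,\gamma\quad\mbox{for some }\gamma\in\tP.
\end{equation}
It is faithful and Zariski-dense, and $\mu_N$ acts by scalars. Let $V=B\times\bC^N$ be the associated equivariant flat bundle.

The restriction of $\rho$ to $\Pi'$ is irreducible, and it is rigid by Weil's rigidity theorem. So it underlies a polarized complex variation of Hodge structure ([S], Lemma 4.5). The Hodge filtration is unique up to renumbering ([De], 1.13), and the flat hermitian form $Q$ is unique up to a scalar. Both are therefore invariant under $\tP$.

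Let $A$ be the smallest nonzero step of the filtration, and choose $Q$ positive on $A$. As $\rho$ is unbounded, $A\ne V$. Differentiation of sections defines a bundle map $\theta:TB\otimes A\to V/A$.

\no{3.2. Lemma.} {\it Let $Y$ be a smooth connected projective variety of dimension $n$ with a surjective morphism to $X'$, and let $S$ be a line subbundle of the pull-back $V_Y$. Then the map $TY\otimes S\to V_Y/S$ given by differentiation is bijective at a general point.}

\pf Let $P\to Y$ be the flat principal ${\rm SL}_N$-bundle of $V_Y$. The bundle and its connection are algebraic. Let $K=\bC(P)$, and let $\mathcal W\subset{\rm Der}_\bC K$ be the $n$-dimensional $K$-space of horizontal vector fields. It is closed under brackets. The subbundle $S$ gives an equivariant, hence submersive, morphism $\phi:P\to\bP^n$. We must show that $\mathcal F=\mathcal W\cap\ker d\phi$ is zero. Assume that it is not.

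Let $K_0\subset K$ be the subfield killed by $\mathcal F$, and put $\mathcal Z={\rm Der}_{K_0}K$. The affine coordinates $y_1,\dots,y_n$ of $\phi$ lie in $K_0$, so $\mathcal F\subset\mathcal Z\subset\ker d\phi$. Number them so that $dy_1,\dots,dy_r$ is a basis of $(\mathcal W/\mathcal F)^*$, and choose dual fields $\partial_1,\dots,\partial_r\in\mathcal W$. For $\xi\in\mathcal F$, the field $[\partial_i,\xi]$ is horizontal and kills $y_1,\dots,y_r$, so it lies in $\mathcal F$. It follows that $\partial_iK_0\subset K_0$, and then that $[\partial_i,\mathcal Z]\subset\mathcal Z$.

Thus $\mathcal Z+\mathcal W$ is closed under brackets. It is also stable under ${\rm SL}_N$. Its vertical part therefore defines a flat subbundle of the adjoint bundle over a Zariski-open subset of $Y$. The monodromy there has finite index in $\rho(\Pi')$, so it is Zariski-dense, and the subbundle is either everything or zero.

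In the first case $\mathcal Z+\mathcal W={\rm Der}_\bC K$. Then $d\phi$ has rank $n$ on $\mathcal W$, contrary to our assumption.

In the second case $\mathcal Z=\mathcal F$. The general fibers of the rational map defined by $K_0$ are then horizontal and of positive dimension. So there is a smooth connected algebraic curve $C$ with a horizontal morphism to $P$ and nonconstant image in $X'$. As $\rho$ is faithful, $\pi_1(C)\to\Pi'$ is trivial. The smooth completion of $C$ then has a nonconstant holomorphic map to $B$, which is impossible. \qed

\no{3.3. Corollary.} {\it For $z$ in a nonempty open subset of $B$, we have $\theta(T_zB\otimes s)=V_z/A_z$ for every nonzero $s\in A_z$. The form $Q$ is negative definite on $A^\perp$.}

\pf The lines $\bC s$ for which surjectivity fails form a Zariski-closed subset of the bundle of lines in $A$ over $X'$. If this subset mapped onto $X'$, it would contain an irreducible $n$-dimensional subvariety mapping onto $X'$. A resolution $Y$ of that subvariety, with its tautological line bundle, would contradict Lemma 3.2. This proves the first assertion. By Griffiths transversality, the step of the Hodge filtration following $A$ is then $V$, which gives the second. \qed

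\no{3.4.} Let $p$ be the rank of $A$ and $q=N-p$. Everything above applies also to the dual of $\rho$, for which $p$ and $q$ are interchanged. {\it So we assume that $p\leqslant q$.}

Choose coordinates in which $Q$ is $|u|^2-|v|^2$ on $\bC^p\oplus\bC^q$ and $A_0=\bC^p$. Then
$$A_z=\{(u,f(z)u)\ |\ u\in\bC^p\},$$
where $f$ is a $\rho$-equivariant holomorphic map from $B$ to the domain $\Omega$ of $q\times p$ matrices of operator norm $<1$, and $f(0)=0$. We use $u$ to trivialize $A$. The metric of $A$ is then $h_z(u)=|u|^2-|f(z)u|^2$.

At $z=0$ the Nakano form of the curvature of $h$ is $|\sum_i\frac{\partial f}{\partial z_i}(0)u_i|^2$. Since any point can serve as the origin, $A$ is Nakano semipositive.

For a unit vector $u$, the map $z\mapsto f(z)u$ sends $B$ to the unit ball of $\bC^q$ and does not increase Kobayashi distances. Hence
\begin{equation}
h_w\leqslant e^{2d_B(z,w)}h_z\qquad(z,w\in B).
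\end{equation}
Let $h^*$ be the dual metric, and let $H=\delta h^*$ be the metric of $A^*\otimes L$. For $0\leqslant t\leqslant1$ we have $e^{2d_B(z,tz)}\leqslant4\delta(tz)/\delta(z)$. Dualizing (2), we get
\begin{equation}
H_z\leqslant4H_{tz}\qquad(0\leqslant t\leqslant1).
\end{equation}
Taking $t=0$, we see that $H$ is bounded.

For a tangent vector $\xi$ of $B$ of Kobayashi length $1$, let $c(\xi)\leqslant1$ be the Kobayashi length of $df(\xi)$. The function $c$ is continuous and $\Pi$-invariant. Over the origin it is the operator norm $\|df_0(\xi)\|$.

\no{3.5. Lemma.} {\it The function $c$ is not identically $1$.}

\pf Assume that it is. For $u\in\bC^p$ and $v\in\bC^q$, let $b(u,v)$ be the linear form $\xi\mapsto{}^tv\,df_0(\xi)\,u$ on $\bC^n$. Then $|b(u,v)|\leqslant|u||v|$. Let $\Sigma\subset\bP^{p-1}\times\bP^{q-1}$ be the real-analytic subset on which equality holds.

For every unit vector $\xi$ there are unit vectors $u,v$ with $b(u,v)(\xi)=1$, and then $b(u,v)=\langle\,\cdot\,,\xi\rangle$. So $b$ maps $\Sigma$ onto $\bP^{n-1}$. Since $p+q-2=n-1$, the set $\Sigma$ does not have measure zero. Hence it is the whole product.

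Polarizing in $u$ and in $v$, we find that $b$ is isometric on $\bC^p\otimes\bC^q$. So $pq\leqslant p+q-1$, and $p=1$. Now $\Omega=B$ and $df_0$ is unitary, so $f$ is an automorphism by Cartan's theorem. It conjugates $\gamma$ to $\rho(\gamma)$ in ${\rm PU}(n,1)$, which contradicts (1). \qed

\sect{4. Two convergent integrals}

\no{4.1. Proposition.} {\it For $u\in\bC^p$, we have $\int_Bh_z(u)\,\delta^{-1}d\lambda<\infty$.}

\pf Let $|u|=1$, $s(z)=(u,f(z)u)$ and $\varphi(z)=h_z(u)=Q(s,s)$. Put $\Delta={\rm tr}_\omega\,i\partial\db$ and $\kappa=-\Delta\log\varphi$. Since $\Delta\varphi\leqslant0$, we have $|\partial\log\varphi|^2\leqslant\kappa$. Therefore
$$\Delta\varphi^{1/2}=\varphi^{1/2}\big(-\tfrac12\kappa+\tfrac14|\partial\log\varphi|^2\big)\leqslant-\tfrac14\kappa\,\varphi^{1/2}.$$
The Green function of $\Delta$ with pole at $0$ is at least a positive constant times $\delta^n$. The Riesz decomposition of the positive superharmonic function $\varphi^{1/2}$ thus gives
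\begin{equation}
\int_B\kappa\,\varphi^{1/2}\delta^n\,dV<\infty.
\end{equation}

Let $\kappa_0(z)$ be the minimum of the squared norm of the covector $\xi\mapsto Q(\theta(\xi\otimes a),v)$, taken over $a\in A_z$ and $v\in A_z^\perp$ with $Q(a,a)=1=-Q(v,v)$. This function is continuous and $\Pi$-invariant. By Corollary 3.3 it is not identically zero. We claim that $\kappa\geqslant\kappa_0$.

The section $s$ takes its values in $W=\bC u\oplus\bC^q$, which has signature $(1,q)$. For $\xi\in T_zB$, let $s'_\xi$ be the component of $\partial_\xi s$ in the negative definite space $W\cap s(z)^\perp$. The Levi form of $-\log\varphi$ at $\xi$ equals $-Q(s'_\xi,s'_\xi)/\varphi$. Now
$$\dim(W\cap A_z^\perp)\geqslant q-p+1\geqslant1,$$
so there is a $v\in W\cap A_z^\perp$ with $Q(v,v)=-1$. By Cauchy-Schwarz,
$$-Q(s'_\xi,s'_\xi)\geqslant|Q(s'_\xi,v)|^2=|Q(\theta(\xi\otimes s),v)|^2.$$
Summing over an orthonormal basis of $T_zB$ proves the claim.

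Fix a relatively compact fundamental domain of $\Pi$. By (2), the function $\varphi^{1/2}\delta^n$ varies by a uniformly bounded factor on each translate of it. The integral of $\kappa_0$ over each translate is the same positive number. So (4) implies that $\int\varphi^{1/2}\delta^ndV<\infty$. Finally, $\varphi\leqslant1$ and $\delta^ndV=\delta^{-1}d\lambda$. \qed

\no{4.2. Proposition.} {\it For $u^*\in(\bC^p)^*$, we have $\int_BH_z(u^*)\,\delta^{-1}d\lambda<\infty$.}

\pf Let $d_\Omega$ be the Kobayashi distance of $\Omega$, so that $\tanh d_\Omega(0,Z)=\|Z\|$. Put
$$\Phi(x,y)=e^{2d_\Omega(f(x),f(y))},\qquad I(r)=\sup_x\int_{d_B(x,y)\leqslant r}\Phi(x,y)\,dV(y).$$
We have $h^*_z(u^*)\leqslant\Phi(0,z)|u^*|^2$, and $d\lambda=\delta^NdV$ with $\delta(z)\leqslant4e^{-2d_B(0,z)}$. So it suffices to prove that $e^{-2Nr}I(r)$ decays exponentially.

We first show that it tends to $0$. The geodesic flow of $X$ is ergodic. By Lemma 3.5 and Birkhoff's theorem, $\int_0^\infty(1-c(\dot\gamma(t)))\,dt=\infty$ for almost every geodesic ray $\gamma$. Hence $e^{-2r}\Phi(\gamma(0),\gamma(r))\to0$. This last property passes to asymptotic rays, so it holds for almost every ray issuing from $0$. As $\Phi\leqslant e^{2d_B}$, dominated convergence shows that the integral defining $I(r)$, taken at $x=0$, is $o(e^{2r}e^{2nr})$. Since $\Phi$ is $\Pi$-invariant and $X$ is compact, $I(r)=o(e^{2Nr})$.

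Next, $\Phi(x,z)\leqslant\Phi(x,y)\Phi(y,z)$. If $d_B(x,z)\leqslant r+r'$, then the points $y$ with $d_B(x,y)\leqslant r+1$ and $d_B(y,z)\leqslant r'+1$ include a ball of radius $1$. Let $v_1$ be the volume of such a ball. Then
$$v_1I(r+r')\leqslant I(r+1)I(r'+1).$$
So $J(r)=e^{-2Nr}I(r+2)/v_1$ satisfies $J(r+r')\leqslant J(r)J(r')$. It is locally bounded and tends to $0$, so it decays exponentially. \qed

\sect{5. Determining the $L^2$-cohomology}

\noindent In this section $m$ is an integer with $0\leqslant m\leqslant n$.

\no{5.1. Lemma.} {\it $\cH^j(A\otimes L^m)=0$ for $j>n-m$.}

\pf Regard $\alpha\in\cH^j(A\otimes L^m)$ as an $(n,j)$-form with values in $A\otimes L^{m-N}$. Multiply the metric of this bundle by $e^{-2j\psi}$. As $A$ is Nakano semipositive and $m-N+2j\geqslant j$, the new curvature is at least $j\omega$. In the new metric, $\alpha'=e^{j\psi}\alpha$ has the pointwise norm that $\alpha$ had in the old one, and
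$$\db\alpha'=je^{j\psi}\,\db\psi\wedge\alpha,\qquad\db^*\alpha'=je^{j\psi}\,(\db\psi\wedge)^*\alpha.$$
The squared norms of these two forms add up to $j^2|\db\psi|^2|\alpha|^2$. So 2.4(c) gives
$$j^2\int_B|z|^2|\alpha|^2dV\geqslant j^2\int_B|\alpha|^2dV.$$
Since $j\geqslant1$ and $|z|<1$, we get $\alpha=0$. \qed

\no{5.2. Lemma.} {\it $\cH^j(A\otimes L^m)=0$ for $j<n-m$.}

\pf By 2.4(b), we must show that every $\alpha\in\cH^i(A^*\otimes L^{N-m})$ with $i>m$ vanishes. We use the trivializations of $A$ and $L$ fixed above. For $z\ne0$, write $\alpha=\alpha_1+\alpha_2$, where $\alpha_2$ is divisible by $\db|z|^2$ and $\alpha_1$ is orthogonal to such forms. Let $|\cdot|_H$ be the norm defined by $H$ and the Euclidean metric on forms. Then
$$\|\alpha\|^2=\int_B\delta^{\,i-m-1}\big(|\alpha_1|^2_H+\delta\,|\alpha_2|_H^2\big)\,d\lambda.$$

For $\frac12\leqslant t<1$, let $\alpha^t$ be the pull-back of $\alpha$ under $z\mapsto tz$. Pull-back respects the above decomposition. The exponent $i-m-1$ is nonnegative and $\delta(z)\leqslant\delta(tz)$. So (3) gives $\|\alpha^t\|^2\leqslant4t^{-2n}\|\alpha\|^2$. As $t\to1$, $\alpha^t$ tends to $\alpha$ uniformly on compact sets, and hence weakly in $L^2$.

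The form $\alpha^t$ is closed on the ball of radius $1/t$. So $\alpha^t=\db\beta$, with $\beta$ smooth on the closure of $B$. Let $\eta$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\eta_R=\eta(\psi/R)$. Then $|\db\eta_R|=O(1/R)$. Since $H$ is bounded and $\beta$ has degree $i-1$,
$$\|\db\eta_R\wedge\beta\|^2=O\Big(R^{-2}\int_{R\leqslant\psi\leqslant2R}\delta^{-1}d\lambda\Big)=O(1/R).$$
Thus $\db(\eta_R\beta)\to\alpha^t$ in $L^2$ as $R\to\infty$. The harmonic form $\alpha$ is therefore orthogonal to every $\alpha^t$, and hence to itself. \qed

\no{5.3. Lemma.} {\it $\cH^{n-m}(A\otimes L^m)\ne0$.}

\pf Choose $u\in\bC^p$ and $u^*\in(\bC^p)^*$ with $u^*(u)=1$. Consider the closed forms
$$\alpha=d\bar z_1\wedge\dots\wedge d\bar z_{n-m}\otimes u,\qquad\beta=d\bar z_{n-m+1}\wedge\dots\wedge d\bar z_n\otimes u^*,$$
with values in $A\otimes L^m$ and $A^*\otimes L^{N-m}$ respectively. Their pointwise squared norms are at most $\delta^nh(u)$ and $\delta^nH(u^*)$. By Propositions 4.1 and 4.2, both forms are square-integrable. The product $\alpha\wedge\beta$ is an $(n,n)$-form with nonzero constant coefficient, so $\int_B\alpha\wedge\beta\ne0$.

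If the harmonic space were zero, then by 2.4(a) $\alpha$ would be an $L^2$-limit of forms $\db\gamma$ with $\gamma$ compactly supported. But $\int_B\db\gamma\wedge\beta=0$ for such $\gamma$. \qed

\no{5.4.} {\it Proof of Theorem 1.3.} The function $m\mapsto\chi(A\otimes L^m)$ is a polynomial of degree $n$ with leading coefficient $p\nu/n!$. Taking its $n$-th difference and multiplying by $N$, we obtain
$$p\,|\chi(X)|=\sum_{m=0}^n\binom nm b_m,\qquad b_m=(-1)^{n-m}N\chi(A\otimes L^m).$$
By the three preceding lemmas and 2.4(d), each $b_m$ is positive. By Lemma 2.3 it is an integer. Moreover, $m$ runs through all residues mod $N$, so one of the bundles $A\otimes L^m$ has weight divisible by $N$. For that bundle $b_m\geqslant N$. Hence $p\,|\chi(X)|\geqslant2^n+n$, and $p\leqslant N/2$. \qed

\vskip1mm
Since $2^N\geqslant N^2$ for $N\geqslant4$, and $|\chi(X)|\geqslant6$ for $N=3$, we have in particular
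\begin{equation}
\nu>\max(1,\,2^N/N^2)\quad\mbox{if $\Pi$ is not arithmetic.}
\end{equation}

\sect{6. The arithmetic groups}

\noindent{\it In this section $\Pi$ is arithmetic and $N\geqslant5$.}

\no{6.1.} Attached to $\Pi$ are a totally real field $k$ of degree $d$, a totally complex quadratic extension $\ell$, and a special unitary $k$-group $G$ defined by a division algebra $\mathcal D$ with center $\ell$. We write $D_k,D_\ell$ for the absolute discriminants, $D_{\ell/k}=D_\ell/D_k^2$, and $h_\ell$ for the class number.

The group $\tP$ lies in the normalizer $\Gamma\subset{\rm SU}(n,1)$ of a principal arithmetic subgroup $\Lambda=G(k)\cap\prod P_v$, with $P_v$ parahoric ([BP], 1.4). Let $\cT$ be the set of finite places $v$ unramified in $\ell$ for which $P_v$ is not hyperspecial. If $\mu$ is the covolume of $\Lambda$, normalized as in [P], then [BP], 4.2 gives
\begin{equation}
\nu=N\mu\,[\Gamma:\tP]/[\Gamma:\Lambda].
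\end{equation}
Prasad's formula ([P], Theorem 3.7) reads
$$\mu=D_k^{(N^2-1)/2}D_{\ell/k}^{s/2}\,C_N^d\prod_ve(P_v),\qquad C_N=\prod_{j=1}^{N-1}\frac{j!}{(2\pi)^{j+1}}.$$
Here $s=(N-1)(N+2)/2$ for odd $N$, and $s=(N+1)(N-2)/2$ for even $N$. By [P], 2.10, we have $e(P_v)>1$ for all $v$, and $e(P_v)\geqslant q_v^N/(q_v+1)>N$ for $v\in\cT$, where $q_v$ is the order of the residue field.

Let $L_j$ be $\zeta_k$ for even $j$ and the quadratic $L$-function $L_{\ell|k}$ for odd $j$. The functional equations turn the formula into
\begin{equation}
\mu=2^{-nd}\prod_{j=2}^N|L_j(1-j)|\prod_ve'(P_v),
\end{equation}
in which the local factors $e'(P_v)$ are positive integers ([PY2], 2.3; [PY3], \S2).

\no{6.2. Lemma.} {\it Every prime factor of $[\Gamma:\Lambda]$ divides $N$, and}
$$[\Gamma:\Lambda]\leqslant2^dh_\ell\,N^{1+\#\cT}.$$

\pf We follow [PY2], 2.5, allowing $N$ to be even. Let $C$ be the center of $G$ and $w=\#\mu_N(\ell)$. By [BP], 2.9, the index is $N/w$ times the order of the image of $\Gamma$ in $H^1(k,C)$. This proves the first assertion.

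The map $H^1(k,C)\to\ell^\times/\ell^{\times N}$ has a kernel of order at most $2$. A class $x$ coming from $\Gamma$ has norm in $k^{\times N}$. Its valuations are divisible by $N$ at all places not over $\cT$. Indeed, this follows from the condition on the norm if $v$ ramifies in $\ell$, and from [BP], 2.3 and 2.7 if $P_v$ is hyperspecial. Over each $v\in\cT$, the condition on the norm leaves at most $N$ possibilities for the valuations mod $N$.

The classes with all valuations divisible by $N$ map to the class group of $\ell$. The kernel of this map lies in the kernel of the norm $U_\ell/U_\ell^N\to U_k/U_k^N$ on units. Here the source has order $wN^{d-1}$. The image contains the squares, so it has order at least $(N/2)^{d-1}$. Altogether the index is at most $(N/w)\cdot2\cdot N^{\#\cT}\cdot h_\ell\cdot2^{d-1}w$. \qed

\no{6.3.} The Brauer-Siegel and Zimmert bounds give $h_\ell\leqslant100D_\ell/16^d$ (take $s=2$ in [PY1], (5)). With 6.1 and 6.2 this yields
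\begin{equation}
100\,\nu>D_k^{(N^2-5)/2}\,D_{\ell/k}^{(N^2-N-6)/4}\,(8C_N)^d.
\end{equation}

Suppose that $k=\bQ$. As $X$ is compact, Meyer's theorem shows that $\mathcal D\ne\ell$. So $\mathcal D$ has local index $r>1$ over some prime $q$. This prime splits in $\ell$, and $r$ divides $N$. The computation in [PY2], 2.3(ii), does not use the parity of $N$. It shows that
$$e(P_q)>(1-q^{-1})\,q^{N^2(1-1/r)/2},$$
and that $e'(P_q)$ is divisible by $q^j-1$ for each $j\leqslant N$ not divisible by $r$. Dirichlet's class number formula gives $2h_\ell<D_\ell$. Hence
\begin{equation}
\nu>D_\ell^{s/2-1}\,(1-q^{-1})\,q^{N^2(1-1/r)/2}\,C_N/N.
\end{equation}
Note that $q\geqslant7$ if $D_\ell=3$, that $q\geqslant5$ if $D_\ell=4$, and that $D_\ell\geqslant7$ otherwise.

\no{6.4. Proposition.} {\it If $N\geqslant6$, then $\nu>2^N/N^2$.}

\pf Assume that $\nu\leqslant2^N/N^2$; for $N=6$ this means $\nu=1$. Put $a_N=(N^2-5)/2$ and $c_N=-\log(8C_N)$. We have $c_6<24.228$ and $c_{10}<48.205$. For $N\geqslant6$,
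$$c_{N+1}-c_N=(N+1)\log2\pi-\log N!<6.3<a_{N+1}-a_N.$$
Dividing the logarithm of (8) by $a_N$, we therefore get
\begin{align}
\log D_k+0.38\log D_{\ell/k}&<1.564\,d+0.298&&(N\geqslant6),\\
\log D_k+0.44\log D_{\ell/k}&<1.015\,d+0.146&&(N\geqslant10).
\end{align}
For $d\geqslant4$ one has $D_k^{1/d}\geqslant725^{1/4}>e^{1.646}$ ([PY2], Proposition 2), which contradicts (10). For $d=3$, (10) gives $D_k<148$, and for $d=2$ it gives $D_k\leqslant30$. So either $k=\bQ$, or $k$ is one of the nine quadratic and two cubic fields in the table below.

\vskip1mm
(i) {\it Let $N\geqslant10$.} Bound (11) excludes the two cubic fields. If $d=2$, then $D_\ell\geqslant117$. The left side of (11) is then at least $0.44\log117+0.12\log5>2.28$, while the right side is $2.176$. So $k=\bQ$. Now $D_\ell\,q\geqslant14$ and $r\geqslant2$, and (9) gives
$$\nu>14^{(N^2-N-6)/4}\,2^{(N+6)/4}\,C_N/(2N).$$
For $N=10$ this exceeds $100$. It more than doubles when $N$ increases by $1$, since $14^{N/2}e^{-6.3}>900$. This contradicts $\nu\leqslant2^N/N^2$.

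\vskip1mm
(ii) {\it Let $6\leqslant N\leqslant9$.} Then $\nu\leqslant6$. By (6) and Lemma 6.2, it is enough to find a prime $\varpi\geqslant11$ dividing the numerator of $\mu$.

Let $\varpi\geqslant11$ be unramified in $k$, so that the mod $\varpi$ cyclotomic character of $k$ has order $\varpi-1$. By Deligne-Ribet [DR], $L_j(1-j)$ is $\varpi$-integral unless the $j$-th power of this character is the character defining $L_j$. For $j\leqslant9$ the exception requires that $\varpi\in\{11,19\}$ and $\ell=k(\sqrt{-\varpi})$. Outside this case, $\varpi$ divides the numerator of $\mu$ as soon as it divides the numerator of one factor of (7).

For $k\ne\bQ$ we use the following values (see [Si] for the method of computing them), together with $\zeta_k(-5)=67/630$ for $D_k=5$.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccccc|cc}
D_k&5&8&12&13&17&21&24&28&29&49&81\\ \hline
\zeta_k(-3)&\frac1{60}&\frac{11}{120}&\frac{23}{60}&\frac{29}{60}&\frac{41}{30}&\frac{77}{30}&\frac{87}{20}&\frac{113}{15}&\frac{157}{20}&\frac{79}{210}&\frac{199}{90}\\
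\varpi&67&11&23&29&41&11&29&113&157&79&199
\end{array}$$
For $D_k=8$ or $21$, the field $\ell=k(\sqrt{-11})$ has $D_{\ell/k}=121$ and is excluded by (10). So in each case the listed prime does what is required.

Finally let $k=\bQ$. If $\ell=\bQ(\sqrt{-11})$, then $L_{\ell|\bQ}(-4)=2550/11$, and we take $\varpi=17$. Otherwise let $q$ and $r$ be as in 6.3. As $r\ne5$, the integer $e'(P_q)$ is divisible by $(q^5-1)/(q-1)$. This number exceeds $5$ and is not divisible by $25$, and its prime factors other than $5$ are $\equiv1$ mod $5$. We take one of them for $\varpi$. \qed

\no{6.5. Proposition} (Prasad-Yeung [PY2]). {\it If $N=5$ and $\nu=1$, then $k=\bQ$, $\ell=\bQ(\sqrt{-7})$, and $\mathcal D$ has degree $5$ and ramifies exactly over $2$.}

\pf Theorem 1 of [PY2] gives $k=\bQ$. For any prime $q$ over which $\mathcal D$ ramifies, we have $r=5$, and (9) becomes
$$1>D_\ell^6\,(q-1)\,q^9\,C_5/5,\qquad\mbox{where } C_5>1.9\cdot10^{-9}.$$
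This fails for $D_\ell=3$, $q\geqslant7$; for $D_\ell=4$, $q\geqslant5$; for $D_\ell\geqslant7$, $q\geqslant3$; and for $D_\ell\geqslant15$, $q=2$. As $2$ splits only when $D_\ell\equiv7$ mod $8$, we are left with $D_\ell=7$ and $q=2$. \qed

\sect{7. The classification and its consequences}

\no{7.1.} {\it Proof of Theorem 1.2.} Let $\nu=1$. By (5), $\Pi$ is arithmetic. By Proposition 6.4, $n\leqslant4$, and Proposition 6.5 describes the case $n=4$. The equality $\chi(X)=n+1$ forces $n$ to be even. It holds for the fake projective planes, and for the fourfolds constructed in [PY2], \S5. \qed

\no{7.2.} {\it Proof of Corollary 1.4.} Let $Z$ be a compact connected K\"ahler-Einstein manifold on which the two Chern numbers take the same values as on $\bP^n_\bC$. Then $c_1^n\ne0$ and $2(n+1)c_1^{n-2}c_2=nc_1^n$. By [CO], $Z$ has constant nonzero holomorphic sectional curvature. So $Z$ is $\bP^n_\bC$ or a ball quotient. In the second case $N^n=c_1^n=(-N)^n\nu$, so $\chi(Z)=n+1$, and $n=2$ or $4$. Conversely, the ball quotients with $\chi=n+1$ have all the Chern numbers of $\bP^n_\bC$, by 2.2. \qed

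\no{7.3.} {\it Proof of Corollary 1.5.} For $n\leqslant4$ we have $|\chi(X)|\geqslant n+1\geqslant5^{n/4}$, and the last inequality is strict unless $n=4$. For $n\geqslant5$, bound (5) and Proposition 6.4 give $|\chi(X)|>2^{n+1}/(n+1)>5^{n/4}$. \qed

\sect{References}

{\small\parindent0pt\parskip1.2mm

[A] Atiyah, M.\,F., {\it Elliptic operators, discrete groups and von Neumann algebras.} Ast\'erisque {\bf 32--33} (1976), 43--72.

[BFMS] Bader, U., Fisher, D., Miller, N., Stover, M., {\it Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds.} Invent.\ Math.\ {\bf 233} (2023), 169--222.

[BU] Baldi, G., Ullmo, E., {\it Special subvarieties of non-arithmetic ball quotients and Hodge theory.} Ann.\ of Math.\ {\bf 197} (2023), 159--220.

[BCFN] Bl\'azquez-Sanz, D., Casale, G., Freitag, J., Nagloo, J., {\it A differential approach to Ax-Schanuel, I.} arXiv:2102.03384.

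[BP] Borel, A., Prasad, G., {\it Finiteness theorems for discrete subgroups of bounded covolume in semisimple groups.} Publ.\ Math.\ IHES {\bf 69} (1989), 119--171.

[CS] Cartwright, D.\,I., Steger, T., {\it Enumeration of the 50 fake projective planes.} C.\,R.\ Acad.\ Sci.\ Paris {\bf 348} (2010), 11--13.

[CO] Chen, B.-Y., Ogiue, K., {\it Some characterizations of complex space forms in terms of Chern classes.} Quart.\ J.\ Math.\ {\bf 26} (1975), 459--464.

[De] Deligne, P., {\it Un th\'eor\`eme de finitude pour la monodromie.} Progr.\ Math.\ {\bf 67}, Birkh\"auser (1987), 1--19.

[DR] Deligne, P., Ribet, K., {\it Values of abelian $L$-functions at negative integers over totally real fields.} Invent.\ Math.\ {\bf 59} (1980), 227--286.

[Dem] Demailly, J.-P., {\it Complex analytic and differential geometry.} Online book, Grenoble (2012).

[DF] Donnelly, H., Fefferman, C., {\it $L^2$-cohomology and index theorem for the Bergman metric.} Ann.\ of Math.\ {\bf 118} (1983), 593--618.

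[EG] Esnault, H., Groechenig, M., {\it Cohomologically rigid local systems and integrality.} Selecta Math.\ {\bf 24} (2018), 4279--4292.

[G] Gromov, M., {\it K\"ahler hyperbolicity and $L_2$-Hodge theory.} J.\ Differential Geom.\ {\bf 33} (1991), 263--292.

[Kl] Klingler, B., {\it Sur la rigidit\'e de certains groupes fondamentaux, l'arithm\'eticit\'e des r\'eseaux hyperboliques complexes, et les ``faux plans projectifs''.} Invent.\ Math.\ {\bf 153} (2003), 105--143.

[P] Prasad, G., {\it Volumes of $S$-arithmetic quotients of semi-simple groups.} Publ.\ Math.\ IHES {\bf 69} (1989), 91--117.

[PY1] Prasad, G., Yeung, S.-K., {\it Fake projective planes.} Invent.\ Math.\ {\bf 168} (2007), 321--370; addendum, {\bf 182} (2010), 213--227. Revised version, arXiv:math/0512115.

[PY2] Prasad, G., Yeung, S.-K., {\it Arithmetic fake projective spaces and arithmetic fake Grassmannians.} Amer.\ J.\ Math.\ {\bf 131} (2009), 379--407.

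[PY3] Prasad, G., Yeung, S.-K., {\it Nonexistence of arithmetic fake compact hermitian symmetric spaces of type other than $A_n$.} J.\ Math.\ Soc.\ Japan {\bf 64} (2012), 683--731; arXiv:0807.2077.

[Si] Siegel, C.\,L., {\it Berechnung von Zetafunktionen an ganzzahligen Stellen.} Nachr.\ Akad.\ Wiss.\ G\"ottingen (1969), 87--102.

[S] Simpson, C., {\it Higgs bundles and local systems.} Publ.\ Math.\ IHES {\bf 75} (1992), 5--95.

[Y1] Yeung, S.-K., {\it Integrality and arithmeticity of co-compact lattices corresponding to certain complex two-ball quotients of Picard number one.} Asian J.\ Math.\ {\bf 8} (2004), 107--130; erratum, {\bf 13} (2009), 283--286.

[Y2] Yeung, S.-K., {\it Classification of surfaces of general type with Euler number $3$.} J.\ Reine Angew.\ Math.\ {\bf 679} (2013), 1--22, and its later correction.

}
\end{document}
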